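\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\TP}{\operatorname{TP}}
\newcommand{\TR}{\operatorname{TR}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\dR}{\operatorname{dR}}
\newcommand{\Fil}{\operatorname{Fil}}

\begin{document}

\title[$K$-theory of weighted homogeneous singularities]{Algebraic
$K$-theory of weighted homogeneous singularities over perfectoid and
regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

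\maketitle

\section*{Introduction}

This paper determines algebraic $K$-groups of a weighted homogeneous
hypersurface relative to an isolated singular point. For the plane
cusp $y^a=x^b$ over a perfect $\mathbb{F}_p$-algebra,
Hesselholt--Nikolaus~\cite[Theorem~A]{hn} expressed these groups in
terms of Witt vectors. We extend their formula to every such
hypersurface, in any number of variables, with no condition on $p$,
and with coefficients that may be of mixed characteristic. If $p$ does
not divide the weight of the equation, then we also treat regular base
rings of characteristic $p$, in all degrees. The proof in~\cite{hn}
uses that the coordinate ring of the cusp is a monoid algebra. We use
instead prismatic cohomology with supports in the singular point.

Let $\cO$ be a perfectoid valuation ring with residue field $k$, for
instance, a perfect field of characteristic $p$ or the ring of
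integers in $\mathbb{C}_p$. We write $\bA=W(\cO^\flat)$, let $\varphi$
be its Frobenius, and let $\xi$ generate the kernel of Fontaine's map
$\bA\to\cO$. For a finite set $I\subset\Z_{\geq0}$, we define
$$\textstyle W_I(\cO)=\bA/\big(\prod_{l\in I}\varphi^{-l}(\xi)\big).$$
This is the ring of Witt vectors $W_s(\cO)$ if $I=\{0,\dots,s-1\}$
by~\cite[Lemma~3.12]{bms1}, and it is $W_{|I|}(\cO)$ if $p=0$ in $\cO$.

We give variables $x_1,\dots,x_n$ positive integer weights
$w_1,\dots,w_n$, let $f$ be a homogeneous element of weight $e>0$ in
$P=\cO[x_1,\dots,x_n]$, and set
$$A=P/(f),\qquad \fa=(x_1,\dots,x_n).$$
We assume throughout that the singularity is isolated, in the sense
that $k[x_1,\dots,x_n]/(f,\partial_1f,\dots,\partial_nf)$ is finite
dimensional. Let $v(m)$ be the $p$-adic valuation of $m$. For
$0\leq j\leq v(e)$, let $n_j$ be the number of variables whose weight
is divisible by $p^j$, and define integers $\mu_j(d)$ by
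$$\sum_d\mu_j(d)z^d=\prod_{p^j\mid w_i}\frac{z^{w_i}-z^e}{1-z^{w_i}}.$$
This is the polynomial that Milnor--Orlik~\cite{mo} attach to the
restriction of $f$ to these variables. We call $j$ \emph{admissible}
if $n_j\equiv n$ modulo $2$. Given an integer $q\equiv n$ modulo $2$,
an admissible $j$, and $m>0$, we set
$$\textstyle b_j(m)=\sum_{r\geq(n_j-q)/2}\mu_j(m+re),\qquad
\beta_j(m)=b_j(m)-b_{j'}(m),$$
where $j'$ is the next admissible integer, and $b_{j'}=0$ if there is
none. Finally, we let $N(I)$ be the sum of the $\beta_j(m)$ over all
admissible $j$ and all positive multiples $m$ of $p^j$ such that
$$I=\{\,l\mid 0\leq l<j,\ n_{l+1}\not\equiv n \bmod 2\,\}
\cup\{j,\dots,v(m)\}.$$

\begin{bigthm}\label{thm:A}
Let $q\geq n-3$. If $q\equiv n$ modulo $2$, then
$$K_q(A,\fa;\Z_p)\simeq\bigoplus_{I\neq\emptyset}
W_I(\cO)^{\,N(I)-\sum_{l>\max I}N(I\cup\{l\})},$$
and otherwise this group is zero. If $\cO=k$ is a field and $B$ is a
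perfect $k$-algebra, then the same formula with $B$ in place of $\cO$
gives the integral groups $K_q(A\otimes_kB,\fa)$.
\end{bigthm}

The isomorphism involves choices. The groups with $q\leq-n$ are always
zero, so for $n\leq2$ the theorem accounts for all degrees. In
general, the bound on $q$ cannot be dropped. We show in
Proposition~\ref{prop:sharp} that for $n=3$ the group in degree $n-4$
is not determined by the weights, and that for every $n\geq4$ the
vanishing can fail in degree $n-5$.

If $f=\pm x_1^{a_1}\pm\dots\pm x_n^{a_n}$ with pairwise relatively
prime exponents $a_i\geq2$, then we take $e=a_1\cdots a_n$ and
$w_i=e/a_i$, and for $r\geq0$ the theorem reads
\begin{equation}\label{eq:brieskorn}
\textstyle K_{2r+n-2}(A,\fa;\Z_p)\simeq
\mathbb{W}_S(\cO)\big/\sum_iV_{a_i}\mathbb{W}_{S/a_i}(\cO).
\end{equation}
Here $S$ is the set of $m>0$ such that $m-re$ is not a linear
combination of $w_1,\dots,w_n$ with positive integer coefficients. The
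case $n=2$ is the formula of~\cite{hn}. When $p$ divides $e$, other
modules than Witt vectors can appear. For $p=2$ and the tacnode
$f=y(y+x^2)$, for example, we find
$K_2(A,\fa;\Z_2)\simeq\cO^2\oplus W_{\{0,2\}}(\cO)$.

To state the second theorem, we assume that $\cO=k$, that $n\geq2$,
and that $p\nmid e$. Let $Z$ be the complement of the origin in the
hypersurface $f(x)=y^e$, where $y$ has weight $1$. It is smooth over
$k[y]$. We let $H$ be the part of weight zero in
$H^{n-1}_{\mathrm{crys}}(Z/W(k)[y])$, with the Frobenius $F$ that
corresponds to $y\mapsto y^p$. This is the $F$-crystal of the Milnor
fiber: if all $w_i=1$, then it is the logarithmic crystalline
cohomology of the projective hypersurface $f=y^e$ with poles along
$y=0$. For $m>0$, let $H_m\subset H$ be the summand on which the group
scheme $\boldsymbol{\mu}_e$, acting on $y$ alone, has character
$\zeta\mapsto\zeta^{-m}$, and set
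$$\Phi=p^{\lceil m/e\rceil}F\colon H_m\to H_{pm},\qquad
N^iH_m=\Phi^{-1}(p^iH_{pm}).$$
Omitting the components of index $\geq ei$ from $p^{-i}\Phi-1$, we
obtain a map
$$\delta_i\colon C_i^0=\bigoplus_{0<m<ei}N^iH_m/mN^{i+1}H_m
\longrightarrow C_i^1=\bigoplus_{0<m<ei}H_m/mH_m,$$
which is linear if $W(k)$ acts on the $m$th summands through
$\varphi^{v(m)}$. For a $k$-algebra $B$, we let $W\Omega_B^j(-)$ be
the additive functor on $W(k)$-modules of finite length that takes
$W_s(k)$ to the de~Rham--Witt group $W_s\Omega_B^j$, and a map
$W_s(k)\to W_{s'}(k)$ given by multiplication by $c\in W(k)$ to the
map that lifts a form and multiplies it by $c$.

\begin{bigthm}\label{thm:B}
In this situation, for every regular noetherian $k$-algebra $B$, there
is a long exact sequence
$$\cdots\to K_q(A\otimes_kB,\fa)\to
\bigoplus_{i\geq1}W\Omega_B^{q+n-2i}(C_i^0)\xrightarrow{\ \delta\ }
\bigoplus_{i\geq1}W\Omega_B^{q+n-2i}(C_i^1)\to\cdots$$
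in which $q$ ranges over all integers. If $n=2$, or if $B$ is smooth
of dimension at most $q-n+3$, then
$$\textstyle K_q(A\otimes_kB,\fa)\simeq
\bigoplus_{j\geq0}W\Omega_B^j(K_{q-j}(A,\fa)),$$
and the right-hand side is given by Theorem~\ref{thm:A}.
\end{bigthm}

We mention the closest earlier results. For the cusp,
Angeltveit~\cite{angeltveit} completed a conditional calculation of
Hesselholt~\cite{hcusp} over regular $\mathbb{F}_p$-algebras, and
Riggenbach~\cite{riggenbach} treated perfectoid rings. The former also
allows $p\mid ab$, which Theorem~\ref{thm:B} does not, and the latter
allows more perfectoid rings than we do. The cases $f=x^e$ and $f=xy$
in characteristic $p$ are due to Hesselholt--Madsen~\cite{hm} and
Hesselholt~\cite{haxes}. The use of the motivic filtration in such
calculations is due to Mathew~\cite{mathew} and Sulyma~\cite{sulyma},
and Bouis~\cite[Remark~3.10]{bouis} asks for a prismatic treatment of
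the cusp. In characteristic zero, cones over smooth varieties were
treated by Corti\~nas--Haesemeyer--Walker--Weibel~\cite{chww}.

\section{Some preparations for the proofs}

For a non-empty subset $J\subset\{1,\dots,n\}$, let
$x_J=\prod_{i\in J}x_i$. Given a functor $E$, we write $E_\fa(A)$ for
the fiber of $E(A)\to\lim_JE(A[x_J^{-1}])$. The topological Hochschild
homology of a graded ring is a sum of weight pieces, and the Frobenius
multiplies weights by $p$; see~\cite[Appendix~A]{ammn}. So we have a
cyclotomic spectrum
$$\textstyle X=\bigoplus_{m>0}X_m,\qquad X_m=\THH_\fa(A)_m.$$

\begin{proposition}\label{prop:trace}
There is a natural equivalence $K(A,\fa)\simeq\TC(X)$. The same holds
for $A\otimes_kB$, if $\cO=k$ and $B$ is a smooth or a perfect
$k$-algebra.
\end{proposition}

\begin{proof}
Let $E$ be the fiber of $K\to\TC$. By Land--Tamme~\cite[Theorem~3.3,
Corollary~3.5, Theorem~A.2]{lt}, it satisfies excision and cdh descent
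and is invariant under nilpotent extensions. In particular, the
relative term $E(\mathfrak{b})$ of an ideal depends only on the
non-unital ring $\mathfrak{b}$. We abbreviate $S=A[x_J^{-1}]$, which
is smooth over the base. The weighted blow-up
$\operatorname{Proj}(\bigoplus_jA_{\geq j})$ is proper over $A$ and is
an isomorphism away from $\fa$. Its standard affine charts and their
intersections are the spectra of the rings $S_{\geq0}$, and $S_{>0}$
is nilpotent modulo $\fa S_{\geq0}$. Hence,
$E(\fa)\simeq\lim_JE(S_{>0})$.

Let $w$ be a common multiple of the weights. We grade the matrix ring
$\Lambda=M_w(S)$ by letting $\Lambda_a$ consist of the matrices whose
$(i,j)$th entry lies in $S_{a+j-i}$, and we embed $S$ as a corner.
Since $S$ has a unit of weight $w$, there is an invertible cyclic
shift matrix $\sigma\in\Lambda_1$. Thus
$\Lambda_{\geq0}=\Lambda_0[\sigma]$ is a twisted polynomial ring, and
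$\Lambda=\Lambda_0[\sigma^{\pm1}]$. The following three assertions
imply the proposition, upon taking the limit over $J$.

First, $E(S_{>0})\to E(\Lambda_{>0})$ is an equivalence. Indeed, we have
$\Lambda_{\geq2w}\subset M_w(S_{\geq w})\subset\Lambda_{>0}$, and the
first ring is an ideal with nilpotent quotient in the other two. So
$E(S_{>0})\simeq E(S_{\geq w})\simeq E(M_w(S_{\geq w}))\simeq
E(\Lambda_{>0})$.

Second, $\THH(\Lambda_{\geq0})\to\THH(\Lambda)\simeq\THH(S)$ is an
equivalence in positive weights. Its cofiber is
$\THH(\Lambda_{\geq0};Q)$ with $Q=\Lambda/\Lambda_{\geq0}$. By the
two-term bimodule resolution of a tensor algebra, this is the cofiber
of a map
$\THH(\Lambda_0;Q\otimes_{\Lambda_0}\Lambda_1)\to\THH(\Lambda_0;Q)$
between spectra of weights $\leq0$.

Third, $K(\Lambda_{\geq0},\Lambda_{>0})\simeq0$. The category of
$\Lambda_0$-modules is that of graded $S$-modules. If the base is a
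valuation ring or is smooth over $k$, then $S$ is coherent of finite
weak dimension~\cite[Section~2]{amm}, so $\Lambda_0$ is regular
coherent, as are the Laurent polynomial rings over it. The assertion
then follows from Waldhausen's vanishing of twisted Nil-groups for
such rings~\cite[Theorems~3 and~4]{waldhausen}. Finally, a localizing
invariant over $k$ that preserves filtered colimits satisfies cdh
descent on perfect schemes, and so it vanishes on all perfect
$k$-algebras if it vanishes on perfect valuation
rings~\cite{km,amm}. We apply this to the fiber of
$K(-\otimes_k\Lambda_{\geq0})\to K(-\otimes_k\Lambda_0)$.
\end{proof}

We next recall prismatic cohomology. Let $\fm\subset\bA$ be the
maximal ideal, and let
$$R=\bA[u,t]/(ut-\xi),\qquad \deg(u)=1,\quad\deg(t)=-1.$$
This is a graded local domain with residue field $k$. The word
\emph{degree}, used alone, refers to this grading. For a graded complex
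$Q$ of $R$-modules, we write $Q^+$ and $Q^-$ for the $(p,\xi)$-completed
base changes along the maps $R\to\bA$ that take $(u,t)$ to $(1,\xi)$
and $(\xi,1)$, respectively. For an animated $\cO$-algebra $S$, the
Nygaard filtration on the Frobenius twisted prismatic cohomology gives
a graded complex
$\cN(S)=\bigoplus_{i\in\Z}\cN^{\geq i}\varphi^*\Delta_{S/\bA}$ of
$R$-modules, where $t$ acts by the transition maps. We use the
following facts from~\cite[Theorem~1.12, Section~8]{bms2},
\cite[Sections~13 and~15]{bs}, and~\cite[Section~5]{bl}.
\begin{enumerate}
\item[(a)] The functor $\cN$ is symmetric monoidal, with values in
degreewise $(p,\xi)$-complete complexes, and it commutes with base
change in $\cO$. The complex $\cN(S)/t$ is zero in negative degrees.
\item[(b)] Up to $p$-completion, $(\cN(S)/u)_i$ is the Hodge
filtration $\Fil_H^i\dR_{S/\cO}$ of the derived de~Rham complex, and
$(\cN(S)/(u,t))_i$ is $(\bigwedge^iL_{S/\cO})[-i]$.
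\item[(c)] The divided Frobenius is a $\varphi$-linear symmetric
monoidal equivalence $\varphi\colon\cN(S)^+\to\cN(S)^-$. We also write
$\varphi$ for its composite with $\cN(S)_i\to\cN(S)^+$, and $\can$ for
$\cN(S)_i\to\cN(S)^-$. If $\cO=k$, then $\cN(S)^-/p=\dR_{S/k}$, and
$\can$ and $\varphi$ induce the maps to it from the Hodge filtration
$(\cN(S)/u)_i$ and the conjugate filtration
$(\cN(S)/t)_i=\Fil^c_i\dR_{S/k}$.
\item[(d)] If the $p$-completion of $S$ is quasisyntomic, then the
$p$-completions of $\THH(S)$, $\TC^-(S)$, and $\TP(S)$ have complete
exhaustive filtrations, compatible with $\varphi$ and $\can$, whose
$i$th graded pieces are the Nygaard completions of $(\cN(S)/t)_i[2i]$,
$\cN(S)_i[2i]$, and $\cN(S)^-[2i]$.
\end{enumerate}
If $S$ is graded, then all of this decomposes by weights, and
$\varphi$ multiplies weights by $p$;
see~\cite[Construction~5.40, Proposition~5.41]{ammn}.

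Borrowing a term from Fontaine--Jannsen~\cite{fj}, we call a
degreewise complete complex a \emph{gauge} if $t$ is an equivalence in
low degrees and $u$ is an equivalence in high degrees. A gauge is
Nygaard complete. By~(b), each $\cN(S)_m$ is a gauge if $S$ is smooth.
The same is true if $S$ has a resolution by polynomial algebras on
generators of weight $\geq1$, since then $\Fil_H^i$ has weights
$\geq i$. The next lemma is a form of the graded Nakayama lemma;
compare~\cite{gl}.

\begin{lemma}\label{lem:nakayama}
Let $Q$ be a gauge. If $Q/(u,t)$ is represented by a complex of finite
free graded $\cO$-modules in cohomological degrees $[a,b]$, then $Q$ is
represented by a complex of free graded $R$-modules with the same
generators.
\end{lemma}

\begin{proof}
Each $(Q/t)_i$ is an iterated extension of pieces of $Q/(u,t)$, so it
has no cohomology above $b$. For large $i$, it is $Q_i/\xi$. By
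completeness and descending induction on $i$, we see that $Q$ has no
cohomology above $b$, and that $Q=0$ if $Q/(u,t)=0$. So the top term
of the given complex lifts to a map $F[-b]\to Q$ with $F$ finite free.
We pass to the cofiber and use induction on $b-a$.
\end{proof}

For $m>0$, the lemma shows that $\cN(\cO[s^{\pm1}])_m$ is a complex
$R\to R$ with generators $s^m$ and $s^m\,d\log s$ and with differential
$c_mt$ for some $c_m\in\bA$. By~(c), $c_m$ is a unit if $p\nmid m$, and
$(c_{pm})=(\varphi(c_m\xi))$. This complex is a coalgebra, because
$\mathbb{G}_m$ is a group, and the dual $R$-algebra is therefore
$$R_m=R/(\pi_0\pi_1\cdots\pi_{v(m)}),\qquad
\pi_0=t,\quad\pi_j=\varphi^j(\xi)\ \text{ for }j\geq1.$$
A $\Z$-grading on $S$ is a coaction $S\to S[s^{\pm1}]$. Hence, by~(a),
$\cN(S)_m$ is naturally an object of the derived category of graded
$R_m$-modules. By~(c), the map
$\varphi\colon\cN(S)_m^+\to\cN(S)_{pm}^-$ is linear, in the derived
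sense, over the isomorphism $\varphi\colon R_m^+\to R_{pm}^-$. We also
note that $R_m\otimes_R^Lk$ is an exterior algebra $k[\iota]$ on a
class of degree $-1$. If $S$ is smooth, then $\iota$ acts on
differential forms by extracting the coefficient of $d\log s$ in the
coaction, that is, by contraction with the Euler vector field.

For the sake of induction, we now also allow $n=0$, with the
understanding that $A=P\otimes^L_{\cO[T]}\cO$, where $T$ maps to $f$
and to $0$.

\begin{proposition}\label{prop:local}
For $m>0$, we have $\cN_\fa(A)_m\simeq M_m[-n]$, where $M_m$ is a
graded $R_m$-module that is the cokernel of an injective map of finite
free $R$-modules. The part of degree $h$ in $\cN_\fa(A)_m/(u,t)$ is
the Koszul complex with differential $df\wedge-$ that has
$(A\otimes_P\Omega_P^r)_{m+(r-h)e}$ in cohomological degree $r$, for
$0\leq r\leq n$.
\end{proposition}

\begin{proof}
Let $\mathcal{K}$ be the Koszul complex with terms
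$A\otimes_P\Omega_P^r$, where the weights of the $r$th term are raised
by $(h-r)e$. Then $(\bigwedge^hL_{A/\cO})[-h]$ is obtained from
$\mathcal{K}$ by omitting the terms with $r>h$. The local cohomology
$R\Gamma_\fa(\Omega_P^r)$ lies in cohomological degree $n$ and has
weights $\leq0$. Hence, $R\Gamma_\fa(A\otimes_P\Omega_P^r)$ lies in
cohomological degrees $\geq n-1$ and has weights $\leq e$. So the
omitted terms have no local cohomology of positive weight. Moreover,
$R\Gamma_\fa(\mathcal{K})\simeq\mathcal{K}$, since the singularity is
isolated. This proves the second statement.

Over $k$, the same argument shows that the cohomology of $\mathcal{K}$
lies in the range $[n-1,n]$, and it has finite total dimension. Each
weight piece of $\mathcal{K}$ is a perfect complex over the local ring
$\cO$, so Lemma~\ref{lem:nakayama} applies with $[a,b]=[n-1,n]$. The
differential of the resulting complex is injective, because its kernel
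is an $R_m$-module and $R$ is a domain.
\end{proof}

Since $\mathcal{K}$ has cohomology in only finitely many weights, the
least degree in which $\cN_\fa(A)_m/t$ is non-zero tends to infinity
with $m$. By~(d), so does the connectivity of the $p$-completion of
$X_m$. Thus Proposition~\ref{prop:trace}, fact~(d), and the
Nikolaus--Scholze formula for $\TC$~\cite{ns} give, for $n\geq1$ and
all $i$, an exact sequence
\begin{multline}\label{eq:exact}
0\to K_{2i-n}(A,\fa;\Z_p)\to\prod_{m>0}(M_m)_i
\xrightarrow{\ \varphi-\can\ }\prod_{m>0}M_m^-\\
\to K_{2i-n-1}(A,\fa;\Z_p)\to0.
\end{multline}
In characteristic $p$, the spectrum $\TC(X)$ is already $p$-complete.
By~(c), the map $\varphi\colon M_m^+\to M_{pm}^-$ is bijective, and
$M_m^-=0$ if $p\nmid m$. If $\can$ is bijective on all factors with
$m\geq m_0$, then these factors form a contractible subcomplex, since
$\varphi$ raises weights, and they may be omitted. For $i\leq0$, this
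applies to all factors.

\begin{lemma}\label{lem:transversal}
If $i\geq n-1$, then
$M_{pm}^-=\varphi((M_m)_i)+\can((M_{pm})_{i+1})$.
\end{lemma}

\begin{proof}
By base change and Nakayama's lemma, we may take $\cO=k$ and work
modulo $p$. Let $E(S)$ be the cofiber of
$\Fil_i^c\oplus\Fil_H^{i+1}\to\dR_{S/k}$. By~(c), it suffices to show
that $H^n(E_\fa(A))=0$. The rings $A[x_J^{-1}]$ are smooth of dimension
$n-1\leq i$, so $E$ vanishes on them, and $E_\fa(A)\simeq E(A)$. The
complexes $(\bigwedge^hL_{A/k})[-h]$ have no cohomology above $n$. So
we must show that $H^n(\dR_{A/k})$ is spanned by the images of
$\Fil_i^c$ and $\Fil_H^{i+1}$.

For a polynomial $P$-algebra $S$, multiplication by
$dx_1\cdots dx_n$ is a map of complexes
$\Omega_{S/P}^\bullet[-n]\to\Omega_{S/k}^\bullet$ that raises the
indices of both filtrations by $n$. By left Kan extension, we obtain
such a map $\dR_{A/P}[-n]\to\dR_{A/k}$. On the Hodge graded pieces of
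index $\geq n$, it is the inclusion of the top term of the Koszul
complex, and the other graded pieces of the target have no $H^n$. The
Hodge filtration is finite in each weight, so the map is surjective on
$H^n$. Now $\dR_{A/P}$ is the base change to $P$ of the divided power
algebra $\dR_{k/k[T]}=k\langle T\rangle$. In this algebra, $T^{[j]}$
lies in $\Fil_H^r$ if $j\geq r$, and in $\Fil^c_{r-1}$ if $j<pr$;
see~\cite[Corollary~3.40, Lemma~3.42]{bhatt}. For $r=i+1-n\geq0$, every
$j$ satisfies one of these conditions.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}

We first determine the modules $M_m$. Let $P_1$ be the quotient of $P$
by the variables of weight prime to $p$. We let
$A_1=P_1\otimes^L_{\cO[T]}\cO$ if $p\mid e$, and $A_1=P_1$ otherwise.
In either case, there is a graded map $A\to A_1$.

If $p\nmid e$ or $p\nmid m$, then $\cN_\fa(A_1)_m=0$. In the first
case, the local cohomology of $\Omega_{P_1}^r$ has weights $\leq0$,
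and in the second case, all weights of $A_1$ are divisible by $p$. If
$p\mid e$, then we let $f'$ be the image of $f$ in $P_1$, with all
weights divided by $p$. It has an isolated singularity, since for
$p\nmid w_i$ the derivative $\partial_if$ has weight prime to $p$ and
so maps to zero in $P_1$. We write $M'$ for the modules attached to
$f'$. If $p$ divides both $e$ and $m$, then
$\cN_\fa(A_1)_m\simeq M'_{m/p}[-n_1]$.

The following is an analogue of the localization theorem in
equivariant cohomology.

\begin{lemma}\label{lem:localization}
The fiber $Q$ of $\cN_\fa(A)_m\to\cN_\fa(A_1)_m$ is a perfect complex
of $R_m$-modules.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:local}, both terms are shifts of cokernels of
matrix factorizations of $\pi_0\cdots\pi_{v(m)}$. Such modules have
periodic resolutions by finite free $R_m$-modules. So $Q$ has a minimal
resolution by finite free modules, and it suffices to prove that
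$$Q\otimes^L_{R_m}k\simeq(Q\otimes^L_Rk)\otimes^L_{k[\iota]}k$$
is finite dimensional. We may take $\cO=k$. The complex
$Q\otimes^L_Rk$ is finite dimensional, and $k\otimes^L_{k[\iota]}k$ has
one class in each degree $\leq0$. Hence, the displayed complex is
finite dimensional in each degree and zero in high degrees. It remains
to see that it is zero in negative degrees.

The bar construction presents $A[x_J^{-1}]\to A_1[x_J^{-1}]$ as a
geometric realization of maps $S\to S_1$, where
$S=P[x_J^{-1}]\otimes k[T]^{\otimes r}$, and where $S_1$ is the quotient
of $S$ by the variables of weight prime to $p$. Thus $Q\otimes^L_Rk$ is
obtained by colimits and finite limits from $k[\iota]$-modules with
cohomology $\ker(\Omega_S^*\to\Omega_{S_1}^*)_m$. Now
$(\Omega_S^*,\iota)$ is the Koszul complex on the variables, each
multiplied by its weight, so it maps quasi-isomorphically onto
$(\Omega_{S_1}^*,0)$. The kernel is therefore a free $k[\iota]$-module,
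and its generators have non-negative degrees. This proves the lemma.
\end{proof}

Over $R_m$ or $R_{pm}^-$, we use the term \emph{stable category} for
the quotient by the perfect complexes of the category of cohomologically
bounded complexes with resolutions by finite free modules. Between
cokernels of matrix factorizations, its morphisms are the module maps
modulo those that factor through a finite free module. This is due to
Buchweitz~\cite{buchweitz}; see~\cite[Theorem~3.1]{bjo} for a version
without noetherian hypotheses.

Let $v=v(m)$. For $I\subset\{0,\dots,v\}$, we set
$g_I=\prod_{l\in I}\pi_{v-l}$. We say that a summand $R/(g_I)$ of $M_m$
is of the \emph{first kind} if $v\in I$, and of the \emph{second kind}
otherwise. If its generator has degree $h$, then its \emph{index} is
defined to be $2h-n$ and $2h-n+1$, respectively. For
$0\leq j\leq v(e)$, let $I_j\subset\Z_{\geq0}$ consist of the $l<j$
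with $n_{l+1}\not\equiv n$ modulo $2$, together with all $l\geq j$ if
$j$ is admissible.

\begin{proposition}\label{prop:structure}
The module $M_m$ is a finite direct sum of modules
$R/(g_{I_j\cap[0,v]})$, where the integer $0\leq j\leq\min\{v,v(e)\}$
is called the level of the summand. The summands of level $0$ are free
over $R_m$. If $p$ divides $e$ and $m$, then $A\to A_1$ induces a
stable isomorphism $M_m\simeq M'_{m/p}[n-n_1]$, which matches the
summands of level $j\geq1$ with those of level $j-1$ and preserves the
index. For admissible $j$ and $q\equiv n$ modulo $2$, there are
$\beta_j(m)$ summands of level $j$ and index $\leq q$.
\end{proposition}

\begin{proof}
If $p\nmid e$ or $p\nmid m$, then $M_m$ is stably zero by
Lemma~\ref{lem:localization}, and hence free. Otherwise, the lemma
gives the stable isomorphism, and by induction on $v(e)$, we may assume
that $M'_{m/p}$ has been decomposed. As an $R_m$-module, its summand
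attached to a set $I'$ is $R/(g_{I'+1})$, and $I'+1$ is a non-empty
proper subset of $\{0,\dots,v\}$. The exact sequence
$$0\to R/(g_I)\xrightarrow{\ g_{I^c}\ }R_m\to R/(g_{I^c})\to0$$
shows that the shift $[1]$ in the stable category replaces $I$ by its
complement $I^c$. It preserves the degree of the generator if $v\in I$
and raises it by one otherwise. So $M'_{m/p}[n-n_1]$ is represented by
a sum $M''$ of non-free cyclic modules with the same indices as before.
Their sets are $I'+1$ if $n-n_1$ is even and $(I'+1)^c$ if it is odd.
This is the recursion satisfied by the sets $I_j$.

We represent the stable isomorphism and its inverse by maps
$M''\to M_m\to M''$. A map from a non-free cyclic module to a free
module is zero modulo $(\fm,u,t)$. So the composite is the identity
modulo this ideal, and hence is an automorphism. Therefore, $M_m$ is
the sum of $M''$ and a module that is stably zero, hence free.

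It remains to count. Let $a(h)$ be the number of summands of the first
kind generated in degree $h$. Since $g_I$ has degree $-1$ for the first
kind and $0$ for the second, the part of degree $h$ in
$M_m\otimes^L_Rk$ has Euler characteristic $a(h)-a(h+1)$. By
Proposition~\ref{prop:local}, this is also the coefficient of
$z^{m+(n-h)e}$ in
$$(1-z^e)\prod_i\frac{z^{w_i}-z^e}{1-z^{w_i}}.$$
Descending induction on $h$ gives $a(h)=\mu_0(m+(n-h)e)$. So there are
$b_0(m)$ summands of the first kind with index $\leq q$. A summand is
of the first kind exactly when its level is admissible. Applying the
count to the $j$th iterate of $f\mapsto f'$, with $j$ admissible, we
find that $b_j(m)$ of these summands have level $\geq j$.
\end{proof}

We fix these decompositions. For any integer $c$, we write
$M_m=M_m^{\leq c}\oplus M_m^{>c}$ according to the index, and we
consider the composite
$$\theta_m\colon(M_m^{\leq c})^+\hookrightarrow M_m^+
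\xrightarrow{\ \varphi\ }M_{pm}^-\twoheadrightarrow(M_{pm}^{\leq c})^-$$
as a map of modules over the local ring $R_m^+\simeq R_{pm}^-$.

\begin{proposition}\label{prop:split}
If $c\geq n-2$, then $\theta_m$ is split surjective.
\end{proposition}

\begin{proof}
We first show that $\theta_m$ has a section in the stable category. If
$p\nmid e$ or $p\nmid m$, then its target is free by
Proposition~\ref{prop:structure}. Otherwise, we use that the functors
$(-)^\pm$ preserve perfect complexes and that $\varphi$ is natural and
linear in the derived sense. It follows that the stable isomorphisms of
Proposition~\ref{prop:structure} identify $\theta_m$ with
$\theta'_{m/p}[n-n_1]$. Since $c\geq n_1-2$, the latter map has a
section by induction on $v(e)$.

Let $Y$ be the target of $\theta_m$. We now have a map $s$ with
$\theta_ms=1-\gamma$, where $\gamma$ factors through a free module.
Write $Y=Y_0\oplus Y_1$ with $Y_0$ free and $Y_1$ a sum of non-free
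cyclic modules. As before, $\gamma(Y_1)\subset\fm Y$, so
$Y_1\subset\operatorname{im}(\theta_m)+\fm Y$.

Next, we apply Lemma~\ref{lem:transversal} with
$i=\lfloor(c+n)/2\rfloor\geq n-1$. Modulo $\fm$, the map $\varphi$
annihilates multiples of $t$ and $\can$ annihilates multiples of $u$.
So $M_{pm}^-/\fm$ is spanned by the summands of $M_m$ generated in
degrees $\leq i$ and the summands of $M_{pm}$ generated in degrees
$>i$. The latter have index $>c$, so they map to zero in $Y$. Among the
former, those of index $>c$ are of the second kind. They give non-free
cyclic $R_m^+$-modules, so they map into $Y_1+\fm Y$. Therefore,
$Y=\operatorname{im}(\theta_m)+Y_1+\fm Y$, and $\theta_m$ is surjective
by Nakayama's lemma. Now $\gamma$ lifts to a map $\gamma'$ with
$\theta_m\gamma'=\gamma$, and $s+\gamma'$ is a section.
\end{proof}

We can now evaluate~\eqref{eq:exact} for $i\geq n-1$. Let $q=2i-n$ and
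$c=q+1$, so that $M_m^{\leq c}$ consists of the summands generated in
degrees $\leq i$. We let $\bA$ act on the terms of weight $m$ through
$\varphi^{v(m)}$. Then $\delta=\varphi-\can$ is linear, and
\begin{equation}\label{eq:pm}
(R/(g_I))^+\simeq W_I(\cO),\qquad
(R/(g_I))^-\simeq W_{I\smallsetminus\{v(m)\}}(\cO).
\end{equation}
Write $(M_m)_i=L_m\oplus L'_m$ with $L_m=(M_m^{\leq c})_i$ and
$L'_m=(M_m^{>c})_i$. Inspection of the cyclic modules shows that the
maps $L_m\to(M_m^{\leq c})^+$ and $L'_m\to(M_m^{>c})^-$ are bijective,
and that $\varphi(L'_m)\subset\fm M_{pm}^-$. We choose $m_0$ such that
$L_m=0$ for $pm\geq m_0$, and omit the factors with $m\geq m_0$. All
modules are now finitely generated.

Let $\delta'$ be the map given by $\varphi$ on the $L_m$ and by $-\can$
on the $L'_m$, and let $\delta''=\delta-\delta'$. Then $\delta'$ is the
direct sum of the maps $L_m\oplus L'_{pm}\to M_{pm}^-$. By
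Proposition~\ref{prop:split}, each of them is split surjective with
kernel $\ker(\theta_m)$. Let $s$ be the sum of their sections. Modulo
$\fm$, the endomorphism $\delta''s$ takes $M_{pm}^-$ to $M_m^-$, so it
is nilpotent. Hence, $\delta s=1+\delta''s$ is an automorphism. We
conclude that $\delta$ is split surjective and that
$$\textstyle\ker(\delta)\simeq\operatorname{coker}(s)\simeq
\ker(\delta')\simeq\bigoplus_m\ker(\theta_m).$$
Thus $K_{q-1}(A,\fa;\Z_p)=0$, and
$$\textstyle K_q(A,\fa;\Z_p)\oplus\bigoplus_m(M_m^{\leq c})^-\simeq
\bigoplus_m(M_m^{\leq c})^+.$$

Cyclic $\bA$-modules have local endomorphism rings, so the
Krull--Schmidt theorem applies. By~\eqref{eq:pm}, the summands of the
second kind cancel. By Proposition~\ref{prop:structure}, there are in
total $N(I)$ summands of the first kind attached to the set $I$. So
$K_q(A,\fa;\Z_p)$ is the sum of cyclic modules whose class in the split
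Grothendieck group is
$$\textstyle\sum_{I\neq\emptyset}N(I)
\big([W_I(\cO)]-[W_{I\smallsetminus\{\max I\}}(\cO)]\big).$$
Collecting terms gives the exponents in the theorem. They are
non-negative. Indeed, if $p\neq0$ in $\cO$, then the elements
$\varphi^{-l}(\xi)$ generate distinct prime ideals, so the $W_I(\cO)$
are pairwise non-isomorphic. The general case follows by lifting the
reduction of $f$ to the completion of $W(k)[p^{1/p^\infty}]$.

Finally, if $\cO=k$ and $B$ is a perfect $k$-algebra, then passing to
$A\otimes_kB$ replaces $M_m$ by $M_m\otimes_{W(k)}W(B)$. By
Proposition~\ref{prop:trace} and flatness, it has the same effect on
the $K$-groups. This proves Theorem~\ref{thm:A}.

To deduce~\eqref{eq:brieskorn}, we note that in that case $n_j=n-1$ for
$1\leq j\leq v(e)$, so only $j=0$ is admissible. The integers
$d=\sum j_iw_i$ with $0<j_i<a_i$ represent, once each, the classes
modulo $e$ that are divisible by no $a_i$. The positive combinations of
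the weights in the class of $d$ are $d,d+e,d+2e,\dots$. Hence, $b_0(m)$
is $1$ if $m\in S$ and no $a_i$ divides $m$, and is $0$ otherwise. So
both sides of~\eqref{eq:brieskorn} are the product, over $m'$ prime to
$p$, of the groups $W_s(\cO)$ with $s=\sum_vb_0(p^vm')$.

\section{Proof of Theorem~\ref{thm:B}}

We now have $\cO=k$ and $p\nmid e$, so $M_m$ is free over $R_m=R/(mt)$.
We first identify the middle map of~\eqref{eq:exact}. Let
$$P_\infty=P\otimes_{k[T]}k[T^{1/p^\infty}],$$
graded by $\Z[1/p]$. Its cotangent complex over $k$ is the base change
of $L_{P/k[T]}$, and its part of integer weights is $P$, since
$p\nmid e$. By Euler's formula, $f$ lies in the ideal generated by its
partial derivatives. So the Koszul complex $(\Omega_P^\bullet,df\wedge-)$
has only top cohomology, which is finite dimensional and annihilated by
$f$. In the proof of Proposition~\ref{prop:local} with $P_\infty$ in
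place of $A$, the omitted terms have integer weights $\leq-e$.
Therefore, for every integer $m>-e$,
$$\cN_\fa(P_\infty)_m\simeq G_m[-n]$$
with $G_m$ a finite free $R$-module generated in non-negative degrees.

Multiplication by the Teichm\"uller lift of $T$ and the map
$P_\infty\to A$ give, for $m>0$, an exact sequence
$$0\to G_{m-e}\xrightarrow{\ T\ }G_m\to M_m\to0,$$
as one checks modulo $(u,t)$. The map $T$ is zero modulo $(u,t)$, and
$M_m$ is free over $R/(mt)$. Hence, $TG_{m-e}=mtG_m$.

Let $\varphi_0\colon G_m^-\to G_{pm}^-$ be the crystalline Frobenius,
that is, the map $\varphi$ in degree $0$. Given a basis of $G_m$, it
takes a generator of degree $h$ to $p^h$ times a member of a basis of
$G_{pm}^-$, by~(c). So $\can$ identifies $(G_m)_i$ with
$\varphi_0^{-1}(p^iG_{pm}^-)$, and on this submodule
$\varphi=p^{-i}\varphi_0$.

Let $\bar m=m-\lceil m/e\rceil e$. The complex $\cN(P_\infty)^-$ is zero
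in negative weights and is $W(k)$ in weight $0$. As $n\geq2$, it follows
that $G_{\bar m}^-$ is the part of weight $\bar m$ in
$H^{n-1}_{\mathrm{crys}}((\mathbb{A}^n\smallsetminus0)/W(k)[T])$. By base
change along $T\mapsto y^e$, we have $H_m=y^{-\bar m}G_{\bar m}^-$, and
$F$ corresponds to $\varphi_0$ followed by the power of $T$ that brings
the weight back into $(-e,0]$. Let $\gamma_m=m(m-e)(m-2e)\cdots$ be the
product of the positive terms in this progression. Since
$TG_{m-e}^-=mG_m^-$ for all $m>0$, we have isomorphisms
$$\alpha_m=T^{\lceil m/e\rceil}/\gamma_m\colon H_m\to G_m^-,\qquad
\varphi_0\alpha_m=(\gamma_{pm}/\gamma_m)\,\alpha_{pm}F.$$
The factors of $\gamma_{pm}$ that are divisible by $p$ are $p$ times the
factors of $\gamma_m$. So $\gamma_{pm}/\gamma_m$ has valuation
$\lceil m/e\rceil$. After rescaling the $\alpha_m$ by units, inductively
on $v(m)$, the map $\varphi_0$ becomes $\Phi$, and
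$$(M_m)_i\simeq N^iH_m/mN^{i+1}H_m,\qquad M_m^-\simeq H_m/mH_m.$$
Moreover, $\mu_0(d)=0$ for $d\geq ne$, so $M_m$ is generated in degrees
$>m/e$. We may therefore omit the factors with $m\geq ei$
from~\eqref{eq:exact}, and what remains is $\delta_i$.

We next introduce $B$. Our constructions will be natural in $B$, so by
Popescu's theorem, we may assume that $B$ is smooth. We abbreviate
$$E_v(B)=\THH(B)^{hC_{p^v}},\qquad\hat E_v(B)=\THH(B)^{tC_{p^v}}.$$
These are algebras over $\TR(B)$, so their homotopy groups are modules
over $W\Omega_B^*$, and the maps
$\can\colon E_v(B)\to\hat E_v(B)$ and
$\varphi\colon E_v(B)\to\hat E_{v+1}(B)$ are linear. We claim that
\begin{equation}\label{eq:fixed}
\begin{aligned}
\pi_*\hat E_v(B)&=\textstyle\bigoplus_{r\in\Z}W_v\Omega_B^*\cdot t^r,\\
\pi_*E_v(B)&=\textstyle\bigoplus_{r\geq0}W_{v+1}\Omega_B^*\cdot u^r\oplus
\bigoplus_{r>0}W_v\Omega_B^*\cdot t^r.
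\end{aligned}
\end{equation}
By Hesselholt~\cite[Theorem~B]{hcurves}, the ring $\TR_*^v(B)$ is a
polynomial algebra over $W_v\Omega_B^*$ on a generator of $\TR_2^v(k)$.
The map to $\pi_*\hat E_v(B)$ takes this generator to a unit and is
bijective in high degrees by~\cite[Corollary~8.18]{bms2}
and~\cite[Corollary~II.4.9]{ns}. This gives the first formula. The maps
$\TR^{v+1}(B)\to E_v(B)$ and $\TR^v(B)\to\hat E_v(B)$ have the same
cofiber, and the classes $\omega t^r$ with $r>0$ that span its homotopy
groups lift to $E_v(B)$. Moreover, $t$ restricts to zero in $E_0(B)$
and $dt=0$, so $t$ annihilates the images of $V^v$ and $dV^v$. These
span the kernel of $W_{v+1}\Omega_B^*\to W_v\Omega_B^*$, and the second
formula follows.

The spectrum attached to $A\otimes_kB$ in Proposition~\ref{prop:trace}
has weight pieces $X_m(B)=X_m\otimes_{\THH(k)}\THH(B)$. Let $v=v(m)$,
and write $\T$ for the circle group. Since $M_m$ is free over $R/(mt)$,
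the $\TC^-(k)$-module $X_m^{h\T}$ is a finite sum of shifts of
$E_v(k)=\TC^-(k)/(p^vt)$. We fix such decompositions. The map
$$X_m^{h\T}\otimes_{\TC^-(k)}\TC^-(B)\to X_m(B)^{h\T}$$
is an equivalence, since both sides are $t$-complete and it is one
modulo $t$. So $X_m(B)^{h\T}$ and $X_m(B)^{t\T}$ are the corresponding
sums of shifts of $E_v(B)$ and $\hat E_v(B)$.

A module map from $\TC^-(k)/(p^vt)$ to a module with even homotopy
groups is determined, up to homotopy, by the image of $1$. Hence, each
matrix entry of the map $\varphi$ on $X_m^{h\T}$ is
$\varphi\colon E_v(k)\to\hat E_{v+1}(k)$ followed by multiplication by
an element of $\pi_*\hat E_{v+1}(k)$, and similarly for $\can$. By base
change, the maps for $B$ have the same description, with the same
elements. In particular, they are $W\Omega_B^*$-linear. In view
of~\eqref{eq:fixed}, the map $\varphi-\can$ on $\pi_q$ is therefore the
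sum over $i$ of the maps obtained by applying
$W\Omega_B^{q+n-2i}(-)$ factorwise to the middle map
of~\eqref{eq:exact}. Omitting the factors with $m\geq ei$, we obtain the
long exact sequence in the theorem.

Under either of the additional hypotheses, only the maps $\delta_i$
with $i\geq n-1$ contribute to $K_q$. We have seen that these are split
surjective with kernel $K_{2i-n}(A,\fa)$, and additive functors preserve
split exact sequences. This proves Theorem~\ref{thm:B}.

\medskip

We end with the examples announced in the introduction.

\begin{proposition}\label{prop:sharp}
Let $\cO=k$ be algebraically closed, and let all $w_i=1$.
\begin{enumerate}
\item Let $p=2$, and let $f(x,y,z)$ define a smooth quintic curve. Then
$K_{-1}(A,\fa)$ is $k^4$ if none of $x^3yz$, $xy^3z$, $xyz^3$ occurs in
$f$, and is $k^2\oplus W_2(k)$ otherwise.
\item Let $n\geq4$, let $p^s\geq n-1$, and let
$f=x_1^e+\dots+x_n^e$ with $e=2p^s+1$. Then $K_{2i-n-1}(A,\fa)\neq0$
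for $2\leq i\leq n-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $0<m<5$, we have $N^1H_m=H_m$, and
$H_m/N^2H_m=(G_{m-5}/t)_0=H_\fa^3(P)_{m-5}$ has dimension $3,1,0,0$,
respectively. So $\ker(\delta_1)$ is the module of pairs
$(a,b)\in H_1/N^2H_1\oplus H_2/2N^2H_2$ with $Fa\equiv b$ modulo $2$.
This is an extension of $k^3$ by $k$. It is annihilated by $2$ if and
only if $F\colon H_1/N^2H_1\to H_2/N^2H_2$ is zero. The latter map is
$\eta\mapsto f\eta^2$ on local cohomology, and its matrix entries are
the coefficients of the three monomials.

(2) The group $\boldsymbol{\mu}_e^n$ acts on $A$. By
Proposition~\ref{prop:local}, the eigenspaces in $M_m$ are free of rank
one over $R/(mt)$. They are indexed by the
$\lambda\in\{1,\dots,e-1\}^n$ with $|\lambda|\equiv m$ modulo $e$, and
the generator has degree $n+(m-|\lambda|)/e$. The Frobenius takes
$(m,\lambda)$ to $(pm,p\lambda\bmod e)$. We consider the direct factor
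of~\eqref{eq:exact} given by the orbit of $m=1$ and
$\lambda=(2,\dots,2,2(p^s-n+2))$. Its generator of weight $1$ has degree
$n-1>i$. Since $2p^s\equiv-1$ modulo $e$, its generator of weight $p^s$
has degree $1<i$. So, modulo $p$, the map $\varphi$ vanishes in weight
$1$ and $\can$ vanishes in weight $p^s$. Hence, modulo $p$, the $s$
non-zero cyclic target factors of weights $p,\dots,p^s$ receive
non-zero maps from at most $s-1$ cyclic source factors, and the cokernel
is non-zero.
\end{proof}

\end{document}
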